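\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\hg}{\hat g}
\newcommand{\hn}{\hat\nabla}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Classification of constant mean curvature $k$-noids]{The classification of constant mean curvature $k$-noids in $\H^2\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $k\geq2$ and $H\in[0,1/2]$ we classify the $k$-noids of genus zero with constant mean curvature $H$ in $\H^2\times\R$. They correspond bijectively to immersed Euclidean $k$-gons, and so form a connected family with $2k-3$ parameters. For $H<1/2$ no symmetry is assumed, and the classification covers every properly embedded surface of genus zero whose $k$ ends are asymptotic to the boundaries of disjoint solid vertical cylinders. For $H=1/2$ we consider symmetric bigraphs with a growth condition. Each surface is the sister of a minimal graph over a polygon of curvature $4H^2-1$, which need be neither convex nor embedded. If $H<1/2$ and this polygon is convex, the $k$-noid is embedded.
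\end{abstract}

\maketitle

\section{Introduction}

Conjugate constructions have produced several analogues of the Jorge--Meeks $k$-noids in $\H^2\times\R$. Minimal examples are due to Pyo \cite{Pyo} and to Morabito and Rodr\'iguez \cite{MR}, who obtain a $(2k-3)$-parameter family from convex polygons. Daniel and Hauswirth \cite{DH} found catenoids with constant mean curvature (cmc) $1/2$. Plehnert \cite{Ple} constructed two families with dihedral symmetry for each $H\in[0,1/2]$, and Castro-Infantes, Manzano and Rodr\'iguez \cite{CMR} extended the first of them and described its ends. Much less is known about uniqueness. The minimal examples with two ends are characterized in \cite{HNST}. For $k\geq3$ no classification seems to be known, even for $H=0$; see the recent account \cite{CR}. In $\R^3$, Alexandrov-embedded $k$-noids with coplanar ends were classified by Cos\'in and Ros \cite{CoR} in the minimal case, and by Gro\ss{}e-Brauckmann, Kusner and Sullivan \cite{GKS} in the cmc case.

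We determine all $k$-noids of genus zero in $\H^2\times\R$ for every $H\in[0,1/2]$. Theorem~\ref{T:main} puts them in bijection with the immersed Euclidean $k$-gons, the objects that occur in the theorem of Cos\'in and Ros. In particular the space of $k$-noids is connected, has $2k-3$ parameters, and does not depend on $H$. For $H<1/2$ we also prove that a convex domain of the sister graph implies embeddedness. This Krust property fails for general sister surfaces when $H>0$ \cite{CMR}.

For $H<1/2$ a $k$-noid is an Alexandrov-embedded surface whose ends are asymptotic to solid vertical cylinders contained in its inside, and its horizontal symmetry is proved. The nodoids of \cite{CMR}, and surfaces with nested ends, are not of this type. For $H=1/2$ the known examples have no asymptotic cylinders. Here we have to assume the horizontal symmetry, together with a condition on the ends; see Definition~\ref{D:bigraph}.

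As in \cite{GKS}, the classifying object is the metric induced by projecting the minimal sister to the base of its fibration. In Section~\ref{S:sister} we show that the height function of the cmc surface solves the spacelike mean curvature equation in this metric. Section~\ref{S:polygons} describes the polygons that serve as domains. In Section~\ref{S:knoids} we prove that each $k$-noid determines such a polygon. In the last section we solve a Dirichlet problem with lightlike boundary values on each polygon and deduce the classification.

\section{Sister surfaces and spacelike graphs}\label{S:sister}

Let $\Sigma(\kappa)$ be the simply connected space form of dimension two and curvature $\kappa\leq0$. We write $\pi$ and $t$ for the projections of $\Sigma(\kappa)\times\R$ to its factors. An \emph{$H$-surface} is an immersed surface $M$ with a unit normal $N$ whose shape operator $A=\nabla N$ has trace $2H$. Thus its mean curvature vector has direction $-N$. Let $g$ be the induced metric, $h=t|_M$ the height, and $\nu=\langle N,\partial_t\rangle$ the angle function. Since $\partial_t$ is parallel,
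\begin{equation}\label{E:basic}
\begin{gathered}
|\nabla h|^2=1-\nu^2,\qquad \nabla^2h=-\nu A,\qquad \nabla\nu=A\nabla h,\\
\Delta h=-2H\nu,\qquad \Delta\nu=-\bigl(|A|^2+\kappa(1-\nu^2)\bigr)\nu .
\end{gathered}
\end{equation}
Where $\nu>0$ we define the \emph{sister metric}
\[
\hg=g-(*dh)^2=dh^2+\nu^2g .
\]
It satisfies $\nu^2g\leq\hg\leq g$ and has area form $\nu\,dA$. We write $\hn$ for its gradient and measure $\hn$ in the metric $\hg$. Then $|\hn h|=|\nabla h|$.

The metric $\hg$ is the pull-back of the base metric to Daniel's minimal sister in $E(\kappa+4H^2,H)$ \cite{Dan}. The next lemma is the composition of Daniel's correspondence with Lee's duality \cite{Lee}. We include a direct proof, whose formulas are needed later.

\begin{lemma}\label{L:duality}
Let $c=\kappa+4H^2$. The sister metric has curvature $c$, and
\begin{equation}\label{E:MCE}
\operatorname{div}_{\hg}\frac{\hn h}{\sqrt{1-|\hn h|^2}}=-2H,\qquad |\hn h|<1.
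\end{equation}
Conversely, a solution $h$ of \eqref{E:MCE} on a simply connected surface $(U,\hg)$ of curvature $c$ is the height of an $H$-surface with $\nu>0$ and sister metric $\hg$. This surface is unique up to isometries of $\Sigma(\kappa)$.
\end{lemma}

\begin{proof}
Consider any metric $g$ and any function $h$ with $|\nabla h|<1$. Put $\nu=(1-|\nabla h|^2)^{1/2}$, $g_0=g-dh^2$ and $\hg=dh^2+\nu^2g$. Every pair $(\hg,h)$ with $|\hn h|<1$ arises from exactly one such pair, namely from $g=\nu^{-2}(\hg-dh^2)$. The Hodge star of $\hg$ maps $dh$ to $\nu\,{*dh}$, so \eqref{E:MCE} is equivalent to $\Delta h=-2H\nu$. Assume this equation.

Where $dh\neq0$, write $\nu=\cos\phi$, $dh=\sin\phi\,\omega_1$ and $\omega_2=*\omega_1$. Let $e_1,e_2$ be the dual frame and $\phi_i=e_i\phi$. Then
\[
d\omega_1=\phi_2\cot\phi\;\omega_1\wedge\omega_2,\qquad d\omega_2=-(\phi_1+2H)\cot\phi\;\omega_1\wedge\omega_2 .
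\]
The coframes $(\nu\omega_1,\omega_2)$ and $(\omega_1,\nu\omega_2)$ are orthonormal for $g_0$ and $\hg$ respectively. Their connection forms are
\begin{equation}\label{E:connection}
\eta_0=\frac{\phi_2\,\omega_1-(\phi_1+2H)\,\omega_2}{\sin\phi},\qquad \hat\eta=\eta_0+2H\,{*dh}.
\end{equation}
Both metrics have area form $\nu\,dA$, and $d\hat\eta-d\eta_0=-4H^2\nu\,dA$. So the curvature of $\hg$ exceeds that of $g_0$ by $4H^2$. The same holds in the interior of $\{dh=0\}$, where $H=0$ and $g_0=\hg$, and hence everywhere.

For an $H$-surface, $g_0$ is the pull-back of the metric of $\Sigma(\kappa)$, which proves the first claim. Conversely, if $\hg$ has curvature $c$, then $g_0$ has a developing map $\Phi$ to $\Sigma(\kappa)$, unique up to isometries. The immersion $(\Phi,h)$ induces $g$, and its mean curvature is $H$ because $\Delta h=-2H\nu$.
\end{proof}

From now on $H\in[0,1/2]$, $\kappa=-1$ and $c=4H^2-1\leq0$.

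\begin{lemma}[Interior estimate]\label{L:harnack}
There is a universal constant $C$ with the following property. If $h$ solves \eqref{E:MCE} on $U$, and the closed $\hg$-ball of radius $\epsilon\leq1$ about $x$ is compact in $U$, then at $x$
\[
|A|\leq C/\epsilon,\qquad |\hn\nu|\leq|\nabla\log\nu|\leq C/\epsilon .
\]
\end{lemma}

\begin{proof}
The universal cover of $U$ is an $H$-surface. It is stable, since $\nu$ is a positive Jacobi field. As $g\geq\hg$, its boundary has $g$-distance at least $\epsilon$ from $x$. On a two-sided stable cmc surface in $\H^2\times\R$ we have $|A|\leq C/\min\{1,\dist(\cdot,\partial)\}$ by \cite{RST}. Harnack's inequality and the Schauder estimates for $\nu$, applied at scale $\epsilon$, now bound $|\nabla\log\nu|$. The remaining inequality follows from $\hg\geq\nu^2g$.
\end{proof}

We also need solutions on compact domains. The barriers are of the kind used in \cite{BS}.

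\begin{lemma}\label{L:dirichlet}
Let $Y$ be a compact connected smooth domain in a surface of curvature $c$. Divide its boundary components into two non-empty sets $\partial_0,\partial_1$, and let $0\leq L<\dist_Y(\partial_0,\partial_1)$. Then \eqref{E:MCE} has a smooth solution $h\geq0$ on $Y$ with $h=0$ on $\partial_0$ and $h=L$ on $\partial_1$.
\end{lemma}

\begin{proof}
We use the continuity method, with $\tau H$ in place of $H$ and boundary values $L_0=0$, $L_1=\tau L$, where $\tau\in[0,1]$. The linearized operator has no term of order zero, and solutions are non-negative by the minimum principle. By standard elliptic theory \cite{GT} it suffices to bound $\nu$ from below.

Let $s_i=\dist_Y(\cdot,\partial_i)$. Choose $\delta>0$ such that $Y$ has exterior tangent discs of radius $\delta$, and let $C$ be the curvature of a circle of radius $\delta$. Define $f$ by $f(0)=0$ and
\[
f'/\sqrt{1-f'^2}=F,\qquad F(s)=\Lambda e^{-2Cs}.
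\]
Take $\Lambda$ so large that $CF>2H$ and $f'>L/\dist_Y(\partial_0,\partial_1)$ on $[0,\operatorname{diam}Y]$.

We claim that $|h-L_i|\leq f(s_i)$ for $i=0,1$. Otherwise choose $x$ and $i$ such that $|h-L_i|-f(s_i)$ has its largest value at $x$. A shortest path from $x$ to $\partial_i$ does not meet $\partial_{1-i}$, since then $f(s_i(x))>f(s_{1-i}(x))+L$ and the other index would give a larger value. So $x$ is an interior point and the path is a geodesic. Extend it to the centre of the exterior disc. The length of nearby geodesics to this centre, minus $\delta$, is a smooth function $\tilde s\geq s_i$ near $x$, with equality at $x$ and with Laplacian at most $C$. The operator in \eqref{E:MCE}, applied to $f(\tilde s)$, gives at most $F'+CF<-2H$. This is impossible, because one of $\pm h-f(\tilde s)$ has a local maximum at $x$. The claim yields $|\hn h|\leq f'(0)<1$ on $\partial Y$.

For the interior, apply Lemma~\ref{L:duality} locally with $\kappa=c-4\tau^2H^2\in[-1,0]$. At a critical point of $\psi=\log\nu+2h$, the equations \eqref{E:basic} give
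\[
\Delta\psi=-|A|^2-(\kappa+4)(1-\nu^2)-4\tau H\nu .
\]
Hence $\psi$ attains its minimum on $\partial Y$ or at a point where $\nu=1$. Since $0\leq h\leq\operatorname{diam}Y$, this bounds $\nu$ from below.
\end{proof}

\section{Reference polygons}\label{S:polygons}

\subsection{Admissible polygons}

A \emph{semi-ideal $k$-gon} is a complete surface $D$ of curvature $c$, homeomorphic to a closed disc minus $k$ boundary points, with two properties:
\begin{itemize}
\item Each boundary component consists of two geodesic rays, the \emph{sides}. They start at a marked point $q_i$, a \emph{vertex}, with interior angle $\theta_i\in(0,\infty)$.
\item The two sides belonging to an end stay at bounded distance.
\end{itemize}
We do not require that $D$ embeds in $\Sigma(c)$. It is a CAT$(0)$ space, so local geodesics are minimizing, two points are joined by only one geodesic, and the distance between geodesics is convex \cite{BH}.

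Let $Q=\{q_1,\dots,q_k\}$ and $r=\dist(\cdot,Q)$. A \emph{$Q$-ray} is a unit speed ray $\sigma\colon[0,\infty)\to D$ with $r(\sigma(t))=t$. We call $D$ \emph{admissible} if its $Q$-rays are exactly its $2k$ sides.

A geodesic segment joining the two sides of an end far out cuts off a convex region. This region develops isometrically onto a region of $\Sigma(c)$ between two asymptotic rays: a cusp if $c<0$, and a half-strip if $c=0$. Let $\sigma$ be one of the two sides, and let
\[
y(x)=\lim_{t\to\infty}\bigl(t-\dist(x,\sigma(t))\bigr)
\]
be the Busemann coordinate of the end. Its level curves are horocyclic arcs or segments, orthogonal to both sides.

\begin{lemma}\label{L:busemann}
Suppose the sides of $D$ are $Q$-rays, and $h$ is a $1$-Lipschitz function on $D$ with $h=r$ on $\partial D$. Then $y\leq h\leq r\leq y+o(1)$ at infinity in each end. Moreover $y=r$ on both sides of the end.
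\end{lemma}

\begin{proof}
We have $h(x)\geq t-\dist(x,\sigma(t))$ for all $t$, and $h\leq r$ since $h$ vanishes on $Q$. For a fixed point $\sigma(t_0)$ of the cusp or half-strip, $r(x)\leq t_0+\dist(x,\sigma(t_0))=y(x)+o(1)$. On the second side $r-y$ is constant, hence zero.
\end{proof}

\subsection{Euclidean polygons}

For $k\geq3$, a \emph{Euclidean $k$-gon} is a compact flat disc $P$ with $k$ marked boundary points, such that the boundary arcs between them are geodesics. All positive interior angles are allowed, so $P$ is in general only immersed in the plane. A Euclidean $2$-gon is a segment.

By the Schwarz--Christoffel formula, a $k$-gon with labelled vertices, $k\geq3$, is given by $k$ cyclically ordered points on the circle modulo M\"obius transformations, by $k$ positive angles with sum $(k-2)\pi$, and by a scale. So for every $k\geq2$ the labelled $k$-gons form a space homeomorphic to $\R^{2k-3}$.

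Put $\sn a=\sinh(\sqrt{-c}\,a)/\sqrt{-c}$ for $c<0$ and $\sn a=a$ for $c=0$. The substitution $a\mapsto\sn a$ used below is known from the comparison of hyperbolic and Euclidean Delaunay triangulations; see \cite{GGLSW}.

\begin{proposition}\label{P:polygons}
For each $c\leq0$ there is a bijection $P\mapsto D_P$ between the isometry classes of Euclidean $k$-gons and those of admissible $k$-gons of curvature $c$. Isometries of $P$ induce isometries of $D_P$. If $c<0$, the angles of $D_{\lambda P}$ tend to zero as $\lambda\to\infty$.
\end{proposition}

\begin{proof}
\emph{The case $c=0$.} Let $D_P$ be $P$ with an orthogonal half-strip attached to each edge. Its sides are $Q$-rays. Any $Q$-ray eventually runs parallel to the sides of a half-strip. Along this part $r-y$ is constant, hence zero, so $r$ vanishes where the ray meets the base. Thus the ray is a side, and $D_P$ is admissible.

Conversely, let $D$ be admissible and flat. In each end move the segment $\{y=\text{const}\}$ down to $y=0$, where its endpoints are vertices. Suppose an interior point of the segment meets $\partial D$ for a first value $y\geq0$. Since the sides are geodesic rays, this point is a vertex. Then $y\leq r$ shows that $y=0$, and that the parallel to the sides from this vertex is an additional $Q$-ray. This is excluded. So each end is a half-strip whose base joins two consecutive vertices through the interior of $D$. By uniqueness of geodesics the bases have disjoint interiors if $k\geq3$, and coincide if $k=2$. They bound the required $k$-gon $P$.

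\emph{The cut locus.} Let $D$ be admissible of any curvature $c\leq0$, and let $\mathcal T$ be the closed set of points with at least two nearest vertices. A shortest segment from $Q$ to a point of a side lies in that side, for otherwise the side would stop minimizing there. So $\mathcal T$ lies in the interior of $D$. By admissibility, each geodesic leaving a vertex into the interior realizes $r$ for a finite time, at which it reaches $\mathcal T$.

Near a point with $m$ nearest vertices, $\mathcal T$ is the Voronoi diagram of $m$ points on a circle of $\Sigma(c)$ about that point. Shortest segments from $Q$ to points diverging in an end subconverge to $Q$-rays, that is, to the sides of this end. Hence far out in an end $\mathcal T$ is the bisector of the two sides. So $\mathcal T$ is a finite geodesic graph with $k$ infinite edges and with nodes of valence at least three. It is a tree, because the interior of $D$ retracts onto it along the shortest segments.

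For $k=2$ the tree is a line, and $D$ is determined by the distance $2a$ of the vertices. We associate with it the segment of length $2\sn a$. Now let $k\geq3$.

The shortest segments from $Q$ to an edge $e$ sweep out two congruent triangles with common side $e$, which are unbounded if $e$ is. These triangles tile $D$. For a node $v$ of $e$ let $r_v=r(v)$, and let $\beta_{v,e}\in(0,\pi)$ be the angle of the two triangles at $v$. Then for each node $v$ and each finite edge $e=vw$,
\begin{equation}\label{E:tree}
\sum_{e\ni v}\beta_{v,e}=\pi,\qquad \sn r_v\,\sin\beta_{v,e}=\sn r_w\,\sin\beta_{w,e},\qquad \beta_{v,e}+\beta_{w,e}<\pi .
\end{equation}

Conversely, take a planar tree of this kind, with numbers $r_v>0$ and $\beta_{v,e}\in(0,\pi)$ satisfying \eqref{E:tree}. Define $a_e$ by $\sn a_e=\sn r_v\sin\beta_{v,e}$, and choose a point $q\in\Sigma(c)$ at distance $a_e$ from an oriented line. The angle between the line and the direction to $q$ increases from $0$ to $\pi$ along the line. Let $v$ and $w$ be the points where it equals $\beta_{v,e}$ and $\pi-\beta_{w,e}$; for an infinite edge put $w$ at infinity. Then $qvw$ is the unique triangle with the given data.

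Gluing two copies of each triangle according to the tree gives a semi-ideal $k$-gon. The distances to $q$ in the single triangles fit together to a $1$-Lipschitz function, which must be $r$. So the tree is the cut locus, and the $k$-gon is admissible.

\emph{The case $c<0$.} The conditions \eqref{E:tree} involve $r_v$ only through $\sn r_v$. Replacing $r_v$ by $\sn r_v$ and keeping the tree and the angles is therefore a bijection from the admissible $k$-gons of curvature $c$ to the flat ones. It commutes with isometries. Scaling $P$ by $\lambda$ multiplies each $\sn a_e$ by $\lambda$. For $c<0$ the angle subtended by a line at distance $a$ tends to zero as $a\to\infty$, which proves the last claim.
\end{proof}

\section{Constant mean curvature $k$-noids}\label{S:knoids}

\subsection{The class of surfaces}

For $H<1/2$, a \emph{solid cylinder} is a set $Z=B\times\R$, where the closed region $B\subset\H^2$ is bounded by a complete curve of curvature $2H$ with respect to the inner normal. For $H=0$ it is a vertical halfspace.

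\begin{definition}\label{D:knoid}
Let $0\leq H<1/2$ and $k\geq2$. A \emph{$k$-noid} is an $H$-surface $M$ in $\H^2\times\R$, homeomorphic to a sphere with $k$ punctures, such that:
\begin{itemize}
\item $M$ is Alexandrov embedded. That is, its immersion extends to a proper immersion of a $3$-manifold $W$ with $\partial W=M$ and outer normal $N$.
\item For each end there is a solid cylinder $Z$ which lifts to the interior of $W$ and to which the end is asymptotic. That is, outside a compact set the outer normal geodesics of $\partial Z$ first meet $M$ at a distance $u$, these points form the end, and $u\to0$ in $C^1$ at infinity.
\end{itemize}
\end{definition}

For embedded surfaces it suffices to know the position of the asymptotic cylinders.

\begin{lemma}\label{L:embedded}
Let $H<1/2$, and let $M$ be a connected, properly embedded $H$-surface of genus zero with $k\geq2$ ends. Suppose the ends are normal graphs, tending to zero in $C^1$, over the boundaries of pairwise disjoint solid cylinders $Z_1,\dots,Z_k$. Then $M$ is a $k$-noid.
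\end{lemma}

\begin{proof}
Two of the $Z_j$ can be joined by a horizontal path which crosses $M$ exactly twice when it is raised high enough. So the points deep inside the cylinders all lie on the same side $W$ of $M$. For $H>0$ this is the mean convex side.

Translate $Z_j$ into itself along a horizontal geodesic orthogonal to its boundary. Each translate has positive distance from the complement of $Z_j$, so it meets $M$ in a compact set. Distant translates lie in $\inn W$. When we move them back, a first contact with $M$, up to and including $Z_j$ itself, would force $M$ to be a cylinder by the maximum principle. Hence $Z_j\subset\inn W$. Finally, far out no other end enters the layer between $Z_j$ and its end, since by embeddedness it would have to remain there.
\end{proof}

\begin{definition}\label{D:bigraph}
For a complete $H$-surface $M$ and $k\geq2$ consider the conditions:
\begin{itemize}
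\item[(B1)] $M$ is obtained by reflection in $\{t=0\}$ from a surface homeomorphic to a closed disc minus $k$ boundary points. On its interior $M^+$ we have $h,\nu>0$, and on its boundary curves $\gamma_1,\dots,\gamma_k$ we have $h=\nu=0$.
\item[(B2)] $\nu\to0$ at infinity.
\item[(B3)] The projected area $\int_{\{0<h<t\}}\nu\,dA$ is $O(t)$ as $t\to\infty$.
\end{itemize}
For $H=1/2$, a \emph{$k$-noid} is a vertical translate of a surface satisfying (B1)--(B3).
\end{definition}

The known examples with $H=1/2$ are sisters of graphs over polygons with half-strips attached, and (B3) reflects the area growth of such domains. We show next that for $H<1/2$ the two definitions describe the same surfaces.

\subsection{Alexandrov reflection}

For embedded minimal surfaces the following symmetry is known \cite{HMR}. Our use of vertical chords follows \cite{KKS}.

\begin{proposition}\label{P:reflection}
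For $H<1/2$, each $k$-noid satisfies {\rm(B1)} and {\rm(B2)} after a vertical translation.
\end{proposition}

\begin{proof}
Condition (B2) is clear. Near an end use coordinates $(x,t,s)$, where $x$ is arc length on $\partial B$ and $s$ is the distance from $Z$. The end is the graph $s=u(x,t)$ outside a square $K$, and $\nu$ has the sign of $-u_t$. By elliptic regularity $u\to0$ in $C^2$.

The equation for $u$ also holds for $u^\lambda(x,t)=u(x,2\lambda-t)$, and its linearization at zero is $\Delta+4H^2-1$. So for $K$ large, $u-u^\lambda$ satisfies a linear elliptic equation with a negative coefficient of order zero. It tends to zero at infinity, hence the maximum principle applies to it on unbounded domains.

Fix $m>0$ such that $K\times[0,m]\subset\inn W$. Then we have:
\begin{itemize}
\item[($*$)] A vertical line descending from a point of the end with $u<m$ and $u_t<0$ stays in $\inn W$ until it meets the same end again.
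\end{itemize}

A \emph{chord} is a vertical segment in $W$ with both endpoints on $M$, or a point of $M$ where $\nu=0$. Its \emph{level} is the height of its midpoint. For large $\lambda$ we have $u^\lambda<m<u$ on $\partial K$. Hence $u^\lambda<u$ on $\{t<\lambda\}\setminus K$, and $u_t<0$ on $\{t=\lambda\}$ by Hopf's lemma. By ($*$) there are no chords of large level. In the same way $u_t>0$ far below, so $\nu$ has zeros. We may therefore assume that the supremum of all levels is $0$.

We claim that it is attained. Suppose not. In each end choose a square $K'$ centred at the origin, such that $u<m$ outside $\inn K'$, and such that $\inn K'$ contains $K$ and its reflections at the levels $|\lambda|\leq1$. As there is no chord of level $\geq0$, outside $\inn K'$ we have $u_t<0$ for $t\geq0$, and by ($*$) also $u<u^0$ for $t>0$. By compactness, $u<u^\lambda$ on $\partial K'\cap\{t>\lambda\}$ for all $\lambda$ near $0$. The maximum principle gives $u<u^\lambda$ on $\{t>\lambda\}\setminus K'$, and $u_t<0$ on $\{t=\lambda\}\setminus K'$. So the chords of level near $0$ have their upper endpoints in a compact set. A limit of them is a chord of level $0$, a contradiction.

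The function $\nu$ has no zeros in $\{h>0\}$. A component of this set with $\nu<0$ would be relatively compact, which is impossible since $h$ is subharmonic there. So $\nu>0$ on $\{h>0\}$. From each point $p$ of this set we can descend in $W$ to the point $p^*$ at height $-h(p)$.

The reflected surface thus lies in $W$. It touches $M$, with the same normal, at the lower end of a chord of level $0$. By the interior or boundary maximum principle there is a component $S$ of $\{h>0\}$ with $S^*\subset M$. At the points of $\partial S$ the projection $\pi$ is not locally injective, so $\nu=0$ and $\nabla h\neq0$ there. Hence $S\cup\partial S\cup S^*$ is open and closed, and equals $M$. The curves $\partial S$, together with the $k$ punctures, form a closed $1$-manifold which divides the sphere into two components. It is a single circle, and (B1) follows.
\end{proof}

\subsection{The ends}

Assume (B1). Along $\gamma_i$ the vector $e_1=\nabla h$ is vertical, and $w=e_1\nu$ is positive by Hopf's lemma. By \eqref{E:basic},
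\begin{equation}\label{E:mirror}
\text{the curvature of $\gamma_i$ in $\H^2$ with respect to $-N$ is }2H-w .
\end{equation}
We call the integral curves of $V=\nabla h/|\nabla h|^2$ \emph{trajectories}. They are parametrized by height.

\begin{lemma}\label{L:ends}
Let $H\in[0,1/2]$, and let $M$ satisfy {\rm(B1)} and {\rm(B2)}.
\begin{enumerate}
\item $|A|$ is bounded, and $M$ subconverges to a vertical cylinder along each divergent sequence. In particular $|A|^2\to4H^2$ and $\nabla\nu\to0$.
\item For large $t_0$, the set $\{0\leq h\leq t_0\}$ is the union of a compact set and $2k$ half-strips, swept out by the trajectories from the tails of the $\gamma_i$. The set $\{h\geq t_0\}$ consists of $k$ half-planes, one in each end. Each is swept out by the trajectories from a level line that joins the two half-strips of its end.
\item $M$ is properly immersed.
\end{enumerate}
\end{lemma}

\begin{proof}
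(1) If $|A|$ were unbounded, rescaling would produce a complete non-flat minimal surface in $\R^3$ with $\nu\equiv0$. There is no such surface. So limits along divergent sequences exist, and they have $\nu\equiv0$.

(2) Outside a compact set $K$ we have $|\nu|<1/2$, hence $|V|<2$. Let $t_0>\max_Kh$. A trajectory through a point of $\{0\leq h\leq t_0\}$ far from $K$ avoids $K$, so it runs through all heights in $[0,\infty)$. This gives the half-strips. A closed component of $\{h=t_0\}$ would bound a disc on which $h$ has an interior extremum. But $h$ is superharmonic on $M^+$ and has no critical point at heights $\geq t_0$. So the level set consists of $k$ lines, and the flow identifies $\{h\geq t_0\}$ with $\{h=t_0\}\times[t_0,\infty)$. Up to a compact set, each half-plane together with its two half-strips is the upper half of an end.

(3) Since $0<w\to0$, the tails of the $\gamma_i$ have curvature in $(-1,1)$. On such a curve, $\cosh$ of the distance to the initial point is strictly convex, so the curve is proper. Now apply (2).
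\end{proof}

\begin{proposition}\label{P:asymptotics}
Let $H<1/2$, and let $M$ satisfy {\rm(B1)} and {\rm(B2)}. Then $M$ is a $k$-noid and satisfies {\rm(B3)}. It has quadratic area growth and finite total curvature.
\end{proposition}

\begin{proof}
Let $\rho$ be the intrinsic distance from a point of $\gamma_1$, so that $\rho\geq|h|$. We have $\Delta\nu=(1-\nu^2-|A|^2)\nu$, and the coefficient tends to $1-4H^2>0$. Far out, balls of a fixed radius $R$ are almost Euclidean. On them $\cosh bx_1+\cosh bx_2$ is a supersolution if $0<b^2<1-4H^2$. For $R$ large this gives $|\nu(p)|\leq\frac12\sup_{B_R(p)}|\nu|$. By iteration and elliptic estimates,
\[
|\nu|+|\nabla\nu|\leq Ce^{-a\rho}\quad\text{for some }a>0 .
\]
Since $A\nabla h=\nabla\nu$, the Gauss curvature $\det A-\nu^2$ is $O(e^{-a\rho})$ as well. By comparison the area growth is quadratic. Hence the Gauss curvature and $\nu$ are integrable, and (B3) holds.

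Fix an end, and let $\ell_t$ be its level line at height $t\geq t_0$. By \eqref{E:connection}, the curvature of $\pi(\ell_t)$ tends to $2H$. Along a trajectory, the projected point moves with speed $\nu/|\nabla h|$, and the tangent of $\pi(\ell_t)$ turns with speed $|\eta_0(V)|$. Both are $O(e^{-a\rho})$. So the curves $\pi(\ell_t)$, based on one trajectory, converge to a complete curve $\Gamma$ of curvature $2H$.

The flux of $\nabla h$ through the arc of $\ell_t$ between two trajectories does not increase with $t$, so the length of this arc stays bounded. Hence the projection of every trajectory of the end converges to a point of $\Gamma$. The projected length of the trajectory above $p$ tends to zero as $p\to\infty$. Therefore the distance from the end to $\Gamma\times\R$ tends to zero. As $|A|$ is bounded, the tangent planes converge too.

The normal projection of the end to $\Gamma\times\R$ is thus a covering over the complement of a compact set. It has one sheet, because it maps $\ell_t$ bijectively onto $\Gamma\times\{t\}$ for large $t$. So the end is the graph of a function $u\to0$. We measure $u$ in the direction of $N$, and let $B$ be the region on the opposite side of $\Gamma$. For $t>0$ we have $u_t<0$, and hence $u>0$. For large $t_1$, the projection $\pi$ maps the part $\{h>t_1\}$ of the end diffeomorphically onto the outer collar $\{0<s<u(x,t_1)\}$ of $B$.

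Attach the regions $B_1,\dots,B_k$ to $M^+\cup\bigcup\gamma_i$ along these collars. We obtain a hyperbolic surface $\Omega$ with boundary curves $\gamma_i$ and a proper local isometry
\begin{equation}\label{E:Omega}
\pi\colon\Omega\to\H^2 .
\end{equation}
Set $h=\infty$ on the $B_j$. Then $W=\{(x,t)\in\Omega\times\R:|t|\leq h(x)\}$ has the properties required in Definition~\ref{D:knoid}.
\end{proof}

\subsection{The polygon of a $k$-noid}

For all $H\in[0,1/2]$ we may now take (B1)--(B3) as the definition of a $k$-noid.

\begin{proposition}\label{P:completion}
For a $k$-noid $M$, the metric completion $D$ of $(M^+,\hg)$ is an admissible $k$-gon of curvature $c$. The curve $\gamma_i$ collapses to the vertex $q_i$, we have $\theta_i=\int_{\gamma_i}w$, and $h=r$ on $\partial D$.
\end{proposition}

\begin{proof}
Let $\Psi\colon M^+\to\Sigma(c)$ be a developing map of $\hg=\omega_1^2+\nu^2\omega_2^2$. Since $\hg\leq g$, and $\hg$ vanishes on the tangents of $\gamma_i$, each curve $\gamma_i$ defines a single point $q_i\in D$. Where $\nu<1/2$, the trajectories have $\hg$-speed $(1-\nu^2)^{-1/2}$. By \eqref{E:connection} their geodesic curvature in $\hg$ is $O(|\nabla\nu|)$.

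\emph{The sides.} Let $\sigma_s(t)$ be the trajectory starting at $\gamma_i(s)$. By (B3) and the coarea formula, almost every level set has finite $\hg$-length. So $\sigma_s(t)$ converges in $D$ as $s\to+\infty$ for almost every $t$. The curves are uniformly Lipschitz, hence they converge locally uniformly to a curve $\sigma\colon[0,\infty)\to D$ with $\sigma(0)=q_i$ and $h(\sigma(t))=t$. By Lemma~\ref{L:ends}(1), the curves $\Psi\circ\sigma_s$ converge locally in $C^1$ to a unit speed geodesic.

Near a point with $t>0$, the curves $\Psi\circ\sigma_s$ are graphs over this geodesic for large $s$. They move strictly monotonically with $s$, because $\Psi$ is a local diffeomorphism. So they foliate a one-sided neighbourhood of the geodesic, and $\sigma(t)$ has a half-disc as a neighbourhood in $D$. The same holds for $s\to-\infty$.

\emph{The vertices.} For small $\epsilon$ we have $\nu<1/2$ on $\{0\leq h\leq\epsilon\}$. The curves $\Psi\circ\sigma_s$, $s\in\R$, start at $\Psi(q_i)$ and have uniformly bounded curvature there. So in polar coordinates $(\varrho,\vartheta)$ on the universal cover of a small punctured disc, they are graphs $\vartheta=\vartheta_s(\varrho)$. Again $\vartheta_s(\varrho)$ is strictly monotone in $s$. For $s\to\pm\infty$ the curves converge to two radii. Hence $q_i$ has a sector of finite positive angle $\theta_i$ as a neighbourhood. The initial direction of $\Psi\circ\sigma_s$ turns with speed $|\hat\eta(e_2)|=w$, which gives the formula for $\theta_i$.

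\emph{The ends.} The function $h$ is $1$-Lipschitz for $\hg$, so it is bounded on Cauchy sequences. By Lemma~\ref{L:ends}(2) the completion has no further points, and it is a closed disc minus $k$ boundary points. By (B3) there are heights $t_n\to\infty$ at which the level lines have bounded $\hg$-length. They join the two sides $\sigma,\sigma'$ of each end. The convex function $\dist(\sigma(t),\sigma'(t))$ is therefore bounded, and $D$ is a semi-ideal $k$-gon.

\emph{Admissibility.} On a side we have $t=h\leq r\leq t$. So the sides are $Q$-rays and $h=r$ on $\partial D$. Along any $Q$-ray the function $r-h$ is non-negative and non-decreasing, and it tends to zero by Lemma~\ref{L:busemann}. Hence $h$ has slope one along the ray. Since $|\hn h|<1$ in the interior, the ray is a side.
\end{proof}

\section{Construction and classification}\label{S:construction}

Let $D$ be an admissible $k$-gon of curvature $c$. In view of Proposition~\ref{P:completion} we consider the problem
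\begin{equation}\label{E:problem}
h\in C^0(D),\qquad h\text{ solves \eqref{E:MCE} in }\inn D,\qquad h=r\text{ on }\partial D .
\end{equation}

\subsection{Boundary construction}

We want the sides to be interior curves of the approximating domains, so that Lemma~\ref{L:harnack} applies along them. Let $X$ be the double of $D$. It is a complete surface of curvature $c$ with cone points at $Q$, and its ends are cusps or flat cylinders. The folding map $X\to D$ preserves lengths. So the distance to $Q$ in $X$ is the even extension of $r$, and the $Q$-rays of $X$ are the sides.

For large $n$, let $X_n$ be $X$ with the discs $\{r<1/n\}$ and the ends $\{y>n\}$ removed. Since $r\geq y$, these two parts of the boundary have distance at least $n-1/n$. Lemma~\ref{L:dirichlet} gives a solution $h_n\geq0$ of \eqref{E:MCE} on $X_n$ with
\[
h_n=0\ \text{ on }\{r=1/n\},\qquad h_n=n-2/n\ \text{ on }\{y=n\}.
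\]

\subsection{Dirichlet solutions}

We show that a limit of the $h_n$ can degenerate only along $Q$-rays. This is a version of the light ray principle of \cite{BS}, and is dual to the method of divergence lines of \cite{Maz}.

\begin{proposition}\label{P:solution}
Problem \eqref{E:problem} has exactly one solution $h$. It is positive off $Q$. Its angle function extends continuously by zero to $\partial D\setminus Q$, and with a universal constant $C$,
\begin{equation}\label{E:gradient}
|A|\leq\frac{C}{\min\{r,1\}},\qquad |\hn\nu|\leq|\nabla\log\nu|\leq\frac{C}{\min\{r,1\}} .
\end{equation}
\end{proposition}

\begin{proof}
Solutions are $1$-Lipschitz. The difference of two solutions vanishes on $\partial D$, and tends to zero at infinity by Lemma~\ref{L:busemann}. So it is zero by the strong maximum principle.

By Lemma~\ref{L:harnack}, the $h_n$ satisfy \eqref{E:gradient} on any compact subset of $X\setminus Q$ once $n$ is large. So for a subsequence, $h_n\to h$ and $\nu_n\to\nu$ locally uniformly on $X\setminus Q$. The limit $h$ is $1$-Lipschitz, with $0\leq h\leq r$. On a side we have $h_n(\sigma(t))\geq h_n(\sigma(n))-(n-t)=t-2/n$, hence $h=r$ there. Near a point where $\nu>0$, the Lipschitz constant of $h$ is less than one. Thus $\nu=0$ on the sides.

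Conversely, suppose $\nu(x)=0$ at some $x\in X\setminus Q$. Let $\tau_n$ be the gradient line of $h_n$ through $x$. We parametrize it by arc length, which is the same for $\hg$ and for the induced metric $g_n$. By \eqref{E:gradient}, $\nu_n\to0$ uniformly on each bounded interval on which $\tau_n$ stays away from $Q$. On such an interval $(h_n\circ\tau_n)'\to1$.

In the limit we obtain a $1$-Lipschitz curve $\tau$ through $x$ with $(h\circ\tau)'=1$. It continues in both directions until it reaches $Q$. Since $h\geq0$ and $h|_Q=0$, it reaches $Q$ backwards but never forwards. With $\tau(0)\in Q$ we get $t=h(\tau(t))\leq r(\tau(t))\leq t$. So $\tau$ is a $Q$-ray, and by admissibility $x$ lies on a side.

Hence $\nu>0$ in $\inn D$. The equation is locally uniformly elliptic along the sequence, so $h$ is a smooth solution there. It is positive by the strong maximum principle, and \eqref{E:gradient} passes to the limit.
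\end{proof}

\begin{proposition}\label{P:surface}
The $H$-surface $M^+$ defined by this solution on $\inn D$ extends by reflection in $\{t=0\}$, without branch points, to a $k$-noid with polygon $D$.
\end{proposition}

\begin{proof}
A path of finite $g$-length in $M^+$ converges in $D$, because $\hg\leq g$. By \eqref{E:gradient}, $\log\nu$ is bounded along the path unless its limit is a vertex. So the limit does not lie in $\partial D\setminus Q$. It remains to study the vertices and the behaviour at infinity.

\emph{Curvature near a vertex.} Let $S=\{r\leq R\}$ be a small sector at $q_i$. For $a>0$ the radial function
\[
f(r)=\int_0^r\frac{a\,ds}{\sqrt{a^2+\sn^2s}}
\]
solves \eqref{E:MCE} with right-hand side zero, so it is a subsolution. We have $f\leq r=h$ on the sides. For small $a$ we also have $f\leq h$ on the arc $\{r=R\}$, where $h$ is positive. Therefore
\[
r-Cr^3\leq f\leq h\leq r\quad\text{on }S .
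\]
Along a radial segment put $\delta=(1-h_r^2)^{1/2}$. Then $\nu\leq\delta$ and $\int_0^r\delta^2\leq2(r-h)\leq Cr^3$. The segment has $g$-speed $\delta/\nu$, so \eqref{E:gradient} gives $|\nu_r|\leq C\delta/r$. On $[r/2,r]$ the minimum of $\nu$ is thus at most $Cr$, and by the Cauchy--Schwarz inequality so is its oscillation. We conclude that
\begin{equation}\label{E:nu}
\nu\leq Cr\quad\text{on }S .
\end{equation}
By \eqref{E:gradient} again, $A\nabla h=\nabla\nu$ is bounded. Since $|\nabla h|\to1$ at $q_i$ and $\operatorname{tr}A=2H$, the shape operator is bounded on $S$.

\emph{Reflection.} For small $\epsilon$ let $U=\{h\leq\epsilon\}\cap S\cap M^+$, and let $\ell=\{h=\epsilon\}\cap U$. On $U$ we have $r\leq2h$ and $|V|\leq2$. By the first paragraph, $\ell$ is complete and each trajectory in $U$ runs through all heights in $(0,\epsilon]$. So $U\cong\ell\times(0,\epsilon]$. Each trajectory enters the connected set $\{r\leq\epsilon\}\cap S\cap M^+\subset U$, hence $\ell$ is connected. It is a line, since a closed curve would enclose a critical point of $h$, contrary to \eqref{E:nu}.

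As $\nabla^2h=-\nu A$ is bounded, $g$ is uniformly equivalent to the product metric on $\ell\times(0,\epsilon]$. The immersion and its normal are Lipschitz, so they extend to $\gamma_i=\ell\times\{0\}$, where $h=\nu=0$. Near a point of $\gamma_i$ the surface is therefore a horizontal $C^{1,1}$ graph over a half-disc $\{t\geq0\}$ in a vertical plane, with vanishing $t$-derivative on $\{t=0\}$. The even extension of this graph is a $C^{1,1}$ solution of the mean curvature equation, hence smooth. We obtain a complete immersed $H$-surface $M$ satisfying (B1).

\emph{Behaviour at infinity.} Consider a sequence $x_n\in M^+$ which diverges in $M$. After passing to a subsequence, it converges to a point of $\partial D$ or diverges in $D$. In the first case $\nu(x_n)\to0$ by Proposition~\ref{P:solution} and \eqref{E:nu}. In the second case take the last unit piece of a shortest segment from $Q$ to $x_n$. By Lemma~\ref{L:busemann}, $h$ increases by $1-o(1)$ along it, so the integral of $\nu^2\leq2(1-h')$ tends to zero. Since $\nu$ is uniformly Lipschitz there, $\nu(x_n)\to0$. This proves (B2).

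Finally, the integral in (B3) is the $\hg$-area of $\{h<t\}$. This set lies in $\{r<t+C\}$, whose area is $O(t)$.
\end{proof}

We can now state the classification. By Lemma~\ref{L:embedded}, it includes for $H<1/2$ all properly embedded surfaces of genus zero whose $k\geq2$ ends are asymptotic to the boundaries of disjoint solid cylinders.

\begin{theorem}\label{T:main}
Let $H\in[0,1/2]$ and $k\geq2$. For each Euclidean $k$-gon $P$ there is a $k$-noid $M_P$ with mean curvature $H$ in $\H^2\times\R$ whose polygon is $D_P$. The map $P\mapsto M_P$ is a bijection from the isometry classes of Euclidean $k$-gons to the congruence classes of $k$-noids. Moreover:
\begin{enumerate}
\item $M_P$ is properly immersed, has a horizontal mirror plane, and inherits the symmetries of $P$. It has quadratic area growth and is conformally a sphere with $k$ punctures. For $H<1/2$ its total curvature is finite.
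\item $M_P$ depends continuously on $P\in\R^{2k-3}$, with respect to smooth convergence on compact sets up to isometries. In particular, any two $k$-noids can be deformed into each other.
\item For $H<1/2$, the surface $M_P$ is embedded if and only if each single mirror curve $\gamma_i$ is embedded. This is the case if $D_P$ is convex. In particular, for every $P$ the surface $M_{\lambda P}$ is embedded for all large $\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{P:reflection} and \ref{P:asymptotics}, the $k$-noids are the vertical translates of the surfaces satisfying (B1)--(B3). The mirror plane is unique, since it contains $\{\nu=0\}$. So Proposition~\ref{P:completion} assigns an admissible $k$-gon to each congruence class. Two $k$-noids with the same polygon have the same height function by Proposition~\ref{P:solution}, hence they are congruent by Lemma~\ref{L:duality}. Each admissible $k$-gon occurs by Proposition~\ref{P:surface}. Together with Proposition~\ref{P:polygons} this gives the bijection.

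(1) An isometry of $D_P$ preserves $h$ by uniqueness, so it is induced by an isometry of $\H^2$. Properness is Lemma~\ref{L:ends}(3). For $H<1/2$, area growth and total curvature were treated in Proposition~\ref{P:asymptotics}.

For $H=1/2$ the ends of $D$ are half-strips, so the area form of $\hg$ has a bounded primitive $\alpha$. Then $*dh+\alpha=dv$ for a function $v$ on $M^+$, which is Lipschitz for $g$. Let $v_R$ be the truncation of $v$ to $[-R,R]$, let $D_R$ be $D$ cut off at $y=R$, and let $E=\{|v|<R\}\cap D_R$. We apply Stokes' theorem on domains exhausting $D_R$ from inside. Since $|\hn h|<1$,
\[
\int_E(1-\nu^2)\,dA=\int_{D_R}dh\wedge dv_R-\int_Edh\wedge\alpha\leq R\operatorname{length}(\partial D_R)+C\operatorname{area}(D_R).
\]
Also $\int_E\nu^2\,dA\leq\operatorname{area}(D_R)$. So $E$ has $g$-area $O(R^2)$, and it contains the upper half of the intrinsic ball of radius $R/C$ about a fixed point of $\gamma_1$.

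In both cases, a complete surface of quadratic area growth is parabolic, so its annular ends are conformally punctured discs.

(2) Let $P_n\to P$. It suffices to prove convergence along a subsequence, so we may assume that the trees of the flat admissible polygons have the same combinatorial type. Their nodes stay bounded. Otherwise three shortest segments from distinct vertices would converge to three $Q$-rays in one end of the limit. So the data in \eqref{E:tree} converge to those of $P$, where finite edges may shrink to points. Hence $D_{P_n}\to D_P$ triangle by triangle.

The height functions subconverge to a $1$-Lipschitz function which equals $r$ on $\partial D_P$. They satisfy \eqref{E:gradient}, so the argument with gradient lines in Proposition~\ref{P:solution} shows that they converge smoothly in $\inn D_P$. By uniqueness the limit is the height of $M_P$. The constant in \eqref{E:nu} is then uniform in $n$, so the complete surfaces $M_{P_n}$ have uniformly bounded curvature. Thus the convergence extends across the mirror curves.

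(3) Suppose each $\gamma_i$ is embedded. It is proper, so it bounds a closed region of $\H^2$ on the side of $N$. Attach these $k$ regions to the surface $\Omega$ of \eqref{E:Omega}. The result is a connected surface without boundary, with a proper local isometry to $\H^2$. This map is a covering, hence bijective. So $\pi$ is injective on $\Omega$, and $M_P$ is embedded. The converse is trivial.

It remains to show that $\gamma_i$ is embedded if $\theta_i\leq\pi$. Here we use Plehnert's Gau\ss{}--Bonnet argument \cite{Ple}; see also \cite{CMR}. Suppose a subarc of $\gamma_i$ is a simple loop, bounding a disc $G$ with one corner. At the point farthest from the corner, the curvature towards $G$ exceeds $1$. By \eqref{E:mirror}, $N$ must therefore point into $G$, and this curvature is $w-2H$. The exterior angle at the corner is at most $\pi$, so
\[
\theta_i\geq\int_{\partial G}w\geq\pi+\operatorname{area}(G)+2H\operatorname{length}(\partial G)>\pi ,
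\]
a contradiction. The statement about $M_{\lambda P}$ follows from Proposition~\ref{P:polygons}.
\end{proof}

\end{document}
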